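# The Subexponential Complexity of the Electronic Schrödinger Equation with Few Nuclei

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the electronic Schrödinger equation does not suffer from the curse of dimensionality when the number of nuclei is bounded. Consider a neutral or positively charged system of $N$ electrons whose nuclear charges and positions are polynomially bounded. A deterministic algorithm computes all its energy levels, and all bound states at least $\varepsilon$ below the ionization threshold, to any inverse polynomial accuracy $\varepsilon$ with $\exp(O(N^{2/3}\ln N))$ operations. The result concerns the exact Coulomb operator in the continuum and needs no gap between its eigenvalues. The algorithm is configuration interaction truncated at excitation level $O(N^{2/3})$. For the approximation of these bound states the exponent $2/3$ is optimal, already for atoms. Our bounds are explicit in the number of nuclei.

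**Keywords:** Antisymmetry, Schrödinger equation, Configuration interaction, Tractability, Complexity.

## 1 Introduction

A wave function of $N$ electrons depends on $3N$ variables. Expanding it in all Slater determinants over an orbital basis costs exponentially much in $N$. It is a basic question whether the structure of the equation, and the Pauli principle in particular, removes this *curse of dimensionality*.

Yserentant [23] proved that bound states have mixed regularity. This leads to sparse expansions whose main convergence rate is independent of $N$; see also [2] and the recent account of Griebel and Hamaekers [9]. The constants and norms in these estimates still depend strongly on $N$.

Weimar [22] studied the dependence on $N$ in the framework of tractability [16]. He showed that approximation on the unit ball of an antisymmetric tensor product space is strongly polynomially tractable if the univariate singular values decay polynomially. However, the initial error of that problem decays superexponentially. A wave function normalized in $L^2$ therefore lies superexponentially far outside the unit ball. To our knowledge, no subexponential bound was known for the solutions themselves, even for the ground state energy of a neutral atom.

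To state the problem, take $K$ nuclei with charges $Z_l\ge1$ at distinct points $a_l\in\mathbb R^3$. Let $|a_l|\le R$ with $R\ge1$, and assume $N\le Z:=\sum_lZ_l$. On the antisymmetric space $\bigwedge^NL^2(\mathbb R^3;\mathbb C^2)$ consider
$$
H=\sum_{i=1}^N\big(-\Delta_i-V(x_i)\big)+\sum_{i<j}\frac1{|x_i-x_j|},\qquad V(x)=\sum_{l=1}^K\frac{Z_l}{|x-a_l|}.
$$
Let $E=E_1\le E_2\le\dots$ be the min-max values of $H$. Let $\Sigma$ be the ground state energy for $N-1$ electrons, with $\Sigma=0$ if $N=1$. By the HVZ theorem [18], the essential spectrum of $H$ starts at $\Sigma$, so $E_j\le\Sigma$ for all $j$. For $\varepsilon\ge0$ we denote by $\mathcal S_\varepsilon$ the spectral subspace of $H$ for $(-\infty,\Sigma-\varepsilon]$.

A toy example suggests the answer. In an atom without electron repulsion, the $\nu$-th shell has $2\nu^2$ orbitals. A ground state fills the shells up to $\nu\approx N^{1/3}$. Antisymmetry thus freezes all but $O(N^{2/3})$ electrons, and the rest can be arranged in $\exp(O(N^{2/3}))$ ways.

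For a neutral atom this picture has no perturbative justification. The repulsion is as large as the kinetic energy, and the Fermi level is not protected by a large gap. We prove that the count $N^{2/3}$ nevertheless remains valid.

The closest earlier results are those of Bach [3] and of Graf and Solovej [8]. In their work on the accuracy of Hartree–Fock theory, they control the *expected* number of excited electrons in the ground state of a large atom. We use a variant of their correlation estimate. We combine it with a count of the mean-field levels near the Fermi level and with an exponential tail bound that is uniform on $\mathcal S_0$. For mean-field bosons, tail bounds for the number of excitations appear in [14].

Section 2 introduces the approximation spaces. Section 3 constructs the reference orbitals and proves the tail bound. Section 4 derives upper and lower complexity bounds, and Section 5 specializes them to neutral systems. Three technical lemmas are proved in the appendix. The following statement summarizes Theorems 2 and 3.

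**Theorem.** Let $Z$, $R$ and $1/\varepsilon$ be bounded by a polynomial in $N$.

- If $K$ is bounded, then $\exp(O(N^{2/3}\ln N))$ operations suffice to compute all $E_j$ within $\varepsilon$. They also suffice to compute Slater determinants whose span approximates every normalized element of $\mathcal S_\varepsilon$ within $\varepsilon$ in $H^1$.
- For $K=1$, such an approximation space may need dimension $2^{N^{2/3}}$.
- For $K=N$, it may need dimension $2^N$.

For comparison, a recent preprint [17] shows that approximating $E$ is QMA-hard when the number of nuclei is unrestricted.

## 2 Spaces with bounded excitation level

Throughout, $c,C>0$ are universal constants that may change from line to line, and $a\lesssim b$ means $a\le Cb$. A *state* is a normalized antisymmetric function in $H^1$, and $\langle\cdot\rangle$ denotes its expectation values.

For a one-particle operator $B$ we write $d\Gamma(B)=\sum_iB_i$. The Pauli principle gives $d\Gamma(B)\le\operatorname{Tr}B$ for $B\ge0$. We put $\mathbf T=d\Gamma(-\Delta)$ and $W=\sum_{i<j}|x_i-x_j|^{-1}$.

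Let $\mathcal K$ be the set of one-particle operators with $0\le\gamma\le1$, $\operatorname{Tr}\gamma\le N$ and $T(\gamma):=\operatorname{Tr}(-\Delta\gamma)<\infty$. The spin-summed density of $\gamma$ is $\rho_\gamma$. Every state $\Psi$ has a density matrix $\gamma_\Psi\in\mathcal K$ of trace $N$, defined by $\langle d\Gamma(B)\rangle=\operatorname{Tr}B\gamma_\Psi$. Set
$$
D(\rho)=\frac12\iint\frac{\rho(x)\rho(y)}{|x-y|},\qquad \operatorname{Ex}(\gamma)=\frac12\iint\frac{|\gamma(x,y)|^2}{|x-y|},
$$
where $|\gamma(x,y)|^2$ is summed over both spins.

Let $\delta(x)=\min_l|x-a_l|$. For $f\ge0$ we have
$$
\int f(\delta(x))\,dx\le4\pi K\int_0^\infty f(t)\,t^2\,dt.\tag{1}
$$
The Lieb–Thirring inequality [13] states that
$$
\int\rho_\gamma^{5/3}\lesssim T(\gamma),\qquad\gamma\in\mathcal K.\tag{2}
$$
Splitting the integral at $\delta=r$, using Hölder's inequality and optimizing $r$ gives the first of the bounds
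$$
\int\frac{\rho_\gamma}{\delta}\lesssim K^{1/3}N^{1/6}T(\gamma)^{1/2},\qquad\int V\rho_\gamma\lesssim ZN^{1/6}T(\gamma)^{1/2},\qquad\langle W\rangle\lesssim N^{7/6}\langle\mathbf T\rangle^{1/2}.\tag{3}
$$
The other two follow from its one-centre case. For the last one, freeze one electron and take it as the centre. With $\Theta:=Z^2N^{1/3}$ we obtain
$$
\operatorname{Tr}(-\Delta-V)\gamma\ge\tfrac12T(\gamma)-C\Theta,\qquad\tfrac12\mathbf T-C\Theta\le H\le2\mathbf T+C\Theta.\tag{4}
$$
In particular, $-C\Theta\le E\le\Sigma\le0$.

For an orthogonal projection $P$ of rank at most $N$, the operator $\mathcal N_P=d\Gamma(1-P)$ counts the electrons outside the range of $P$. Let $\mathcal Y$ be an $M$-dimensional orbital space containing this range. The *configuration interaction space* of level $L\in\mathbb N$ is
$$
\mathcal V(\mathcal Y,P,L)=\Big\{\Psi\in\textstyle\bigwedge^N\mathcal Y:\ \mathbf 1(\mathcal N_P>L)\Psi=0\Big\}.
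$$
In an orthonormal basis adapted to $P$, each of its determinants uses at most $L$ orbitals outside the range of $P$ and omits at most $L$ orbitals inside it. Hence
$$
\dim\mathcal V(\mathcal Y,P,L)\le(M+1)^{2L}.\tag{5}
$$

We need two tools. The first is a version of the correlation estimate of [3, 8]. A complete proof is in the appendix.

**Lemma 1.** Let $\Psi$ be a state, $\gamma=\gamma_\Psi$, and let $P\in\mathcal K$ be a projection. Put $n=\operatorname{Tr}(1-P)\gamma+\operatorname{Tr}P(1-\gamma)$. Then
$$
\langle W\rangle\ge D(\rho_\gamma)-\operatorname{Ex}(P)-CN^{1/6}\big(T(\gamma)+T(P)\big)^{1/2}n^{1/3}.
$$

The second is an Agmon-type estimate [1] for a whole spectral subspace; compare [10].

**Lemma 2.** Let $F$ be bounded and self-adjoint, and suppose that $e^{\pm F}$ preserve the form domain of $H$. Let $G$ be an orthogonal projection with $FG=0$. Assume that for some $a>0$, $b\ge0$ and all $u$ in the form domain,
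$$
\operatorname{Re}\langle e^Fu,(H-\lambda)e^{-F}u\rangle\ge a\|u\|^2-b\|Gu\|^2.
$$
Then $\|e^F\Psi\|^2\le(b/a)\|\Psi\|^2$ for all $\Psi$ in the range of $\mathbf 1(H\le\lambda)$.

*Proof.* For $t\ge0$ put $\Psi_t=e^{t(H-\lambda)}\Psi$ and $y(t)=\|e^F\Psi_t\|^2$. Since $\|\Psi_t\|\le\|\Psi\|$, the function $y$ is bounded. The assumption with $u=e^F\Psi_t$ gives $y'\ge2ay-2b\|\Psi\|^2$. If $ay(0)>b\|\Psi\|^2$, then $y$ would grow exponentially. ∎

## 3 Reference orbitals

### 3.1 Basic definitions and the main result

We call $z\in[1,Z]$ *admissible* if $z=Z$, or if $Z_l\le z$ for all $l$ and $|a_k-a_l|\ge2z^{-1/3}$ for all $k\ne l$. In either case $Z\le Kz$. Fix an admissible $z$ and put
$$
m=\min\big\{K(z^{2/3}+\ln K),\ K^3N^{2/3}\big\}.\tag{6}
$$

The reference orbitals come from the convex *reduced Hartree–Fock functional*
$$
\mathcal E(\gamma)=\operatorname{Tr}(-\Delta-V)\gamma+D(\rho_\gamma).
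$$
Let $\mathcal Y\subset H^1(\mathbb R^3;\mathbb C^2)$ have finite dimension at least $N$. Let $\gamma'$ minimize $\mathcal E$, up to an additive error $1$, among the elements of $\mathcal K$ with trace $N$ and range in $\mathcal Y$. Take orthonormal eigenvectors for the $N$ largest eigenvalues of $\gamma'$, and discard those with eigenvalue below $1/2$. The projection $P'$ onto the span of the remaining ones is called a *reference projection* for $\mathcal Y$.

**Theorem 1.** Suppose that $\bigwedge^N\mathcal Y$ contains a state with $\langle H\rangle\le\Sigma+1$. Let $P'$ be a reference projection for $\mathcal Y$. Then for all $\Psi\in\mathcal S_0$ and $t\ge0$,
$$
\big\|\mathbf 1(\mathcal N_{P'}>Cm+t)\Psi\big\|\le C\exp\big(-c\,t\,m^{-2/3}\big)\|\Psi\|.\tag{7}
$$

### 3.2 Proof of Theorem 1

Let $C_0$ be a large universal constant. It suffices to prove (7) with $m$ replaced by any number $\lesssim m$. If $Z\le C_0K^3N$, the choice $z=Z$ gives $K(z^{2/3}+\ln K)\lesssim K^3N^{2/3}$. So we only need to treat two cases. In each we fix an energy window $w$ and a kinetic energy scale $\tau$.

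- **Case I.** $z$ is admissible, $\ m=K(z^{2/3}+\ln K)$, $\ w=z^{8/9}$, $\ \tau=Kz^{7/3}$.
- **Case II.** $z=Z\ge C_0K^3N$, $\ m=K^3N^{2/3}$, $\ w=Z^2/(K^3N)$, $\ \tau=K^2\Theta$.

Since $\mathcal N_{P'}\le N$, we may also assume $N\ge C_0m$. In both cases direct substitution, using $N\le Z\le Kz$ and $z\le Z$, gives
$$
1\le w\le\Theta/N,\qquad N\le\tau,\qquad N^{1/6}\tau^{1/2}\le wm^{2/3},\qquad\Theta\le wm^{7/3}.\tag{8}
$$

We also have
$$
\Sigma-E\lesssim wm.\tag{9}
$$
Indeed, separating the last electron and dropping its repulsion shows that every state satisfies $\langle H\rangle\ge\Sigma+N^{-1}\operatorname{Tr}(-\Delta-V)\gamma_\Psi$. In Case II, (4) then gives $\Sigma-E\lesssim\Theta/N\le wm$.

In Case I we use $V\le z/\delta+CK^{2/3}z^{4/3}$. This is trivial for $z=Z$. For separated nuclei it holds because, for $j\ge2$, the $j$-th nearest nucleus to any point is at distance $\gtrsim(j/z)^{1/3}$. Now (3) and $N\ge Kz^{2/3}$ give
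$$
\Sigma-E\lesssim z^2(K/N)^{2/3}+K^{2/3}z^{4/3}\lesssim Kz^{14/9}\le wm.
$$

Next we introduce the exact mean field, which is used only in the analysis. The functional $\mathcal E(\gamma)+w\operatorname{Tr}\gamma$ has a minimizer $\gamma_0$ on $\mathcal K$. This follows by the direct method, as in [20]: the functional is coercive by (4) and weakly lower semicontinuous, and the constraint $\operatorname{Tr}\gamma\le N$ is weakly closed.

Put $\rho=\rho_{\gamma_0}$, $\varphi=V-\rho*|x|^{-1}$ and $h=-\Delta-\varphi$. Then
$$
\mathcal E(\gamma)-\mathcal E(\gamma_0)=\operatorname{Tr}h(\gamma-\gamma_0)+D(\rho_\gamma-\rho)\ge\operatorname{Tr}h(\gamma-\gamma_0).\tag{10}
$$
Taking the first variation shows that $\gamma_0$ minimizes $\operatorname{Tr}(h+w)\gamma$ on $\mathcal K$. The negative spectrum of $h$ is discrete. Let $e_N$ be the $N$-th min-max value of $h$, and define
$$
\mu=\min\{-w,e_N\},\qquad U=\varphi+\mu,\qquad A=h-\mu=-\Delta-U.
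$$
The minimizing property means that
$$
\mathbf 1(A<0)\le\gamma_0\le\mathbf 1(A\le0),\qquad\text{and}\qquad\mu=-w\ \text{ if }\operatorname{Tr}\gamma_0<N.\tag{11}
$$
For $u\in H^2$ and real, bounded, Lipschitz $\chi$ we have the localization identity
$$
\operatorname{Re}\langle\chi^2u,Au\rangle=\int\Big(|\nabla(\chi u)|^2-U\chi^2|u|^2-|\nabla\chi|^2|u|^2\Big).\tag{12}
$$

Define the local wave number $\kappa>0$ by
$$
\kappa^2=\min\{z/\delta,\ \delta^{-4}+\delta^{-2}\}.
$$

**Lemma 3.**

(a) $U\le C\kappa^2$ away from the nuclei.

(b) The density of $\mathbf 1(A\le0)$ is at most $C\kappa^3$ where $\delta\ge1/z$.

(c) The density of $\mathbf 1(-w\le A\le0)$ is at most $C(w\kappa+\kappa^2/\delta)$ where $\delta\ge2/z$.

Part (a) is a Sommerfeld-type bound; compare [21, 7]. Part (c) is related to local Weyl laws for rough potentials [4]. The appendix gives direct proofs.

From now on, $P=\mathbf 1(A<-w)$. The next proposition says that these deep orbitals hold all but $O(m)$ electrons.

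**Proposition 1.** We have $\int U_+^{5/2}\lesssim\tau$, $\ T(P)\le T(\gamma_0)\lesssim\tau$, and $N-\operatorname{rank}P\lesssim m$.

*Proof. Step 1: the Fermi level.* If $\mu<-w$, then $\operatorname{Tr}\gamma_0=N$ and $N\mu\ge\operatorname{Tr}h\gamma_0\ge-C\Theta$. Together with (8), this gives $|\mu|\lesssim\Theta/N$ in all cases.

In Case II we also need a lower bound on $|\mu|$. Let $Z_1\ge Z/K\ge C_0N$ be the largest charge. Take the span of the first $2N$ product sine functions, with one fixed spin, on a cube of side $\ell$ centred at $a_1$. On this space $-\Delta\lesssim N^{2/3}\ell^{-2}$ and $V\ge Z_1/\ell$.

The normalized sine functions are bounded by $(2/\ell)^{3/2}$. So the compression of $\rho*|x|^{-1}$ to their span has trace $\lesssim N^2/\ell$. It is therefore $\lesssim N/\ell$ on an $N$-dimensional subspace, and
$$
e_N\le CN^{2/3}\ell^{-2}-Z_1/(2\ell).
$$
Optimizing $\ell$ gives $e_N\le-cZ^2K^{-2}N^{-2/3}$. This is below $-w$ because $N^{1/3}\ge C_0$. Thus
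$$
|\mu|\gtrsim Z^2K^{-2}N^{-2/3}\quad\text{and}\quad\operatorname{Tr}\gamma_0=N\qquad\text{in Case II.}\tag{13}
$$

*Step 2: kinetic energy.* In Case I, Lemma 3(a) and (1) give $\int U_+^{5/2}\lesssim Kz^{7/3}$. In Case II, the bound $U\le Z/\delta-|\mu|$ gives $\int U_+^{5/2}\lesssim KZ^3|\mu|^{-1/2}\lesssim K^2\Theta$. By Hölder's inequality and (2),
$$
\operatorname{Tr}A\gamma\ge\tfrac12T(\gamma)-C\tau,\qquad\gamma\in\mathcal K.\tag{14}
$$
Since $\operatorname{Tr}A\gamma_0\le0$, we get $T(\gamma_0)\lesssim\tau$.

*Step 3: $N-\operatorname{Tr}\gamma_0\lesssim m$.* By (11) and (13), we may assume Case I and $\mu=-w$. On $\{\delta>w^{-1/4}\}$ the function $\varphi$ is subharmonic and tends to zero at infinity. On the boundary, $\varphi=U+w\le Cw$ by Lemma 3(a). The maximum principle gives
$$
\varphi(x)\le Cw^{3/4}\sum_l|x-a_l|^{-1}
$$
on this set. Multiply by $|x|$ and average over large spheres. By Newton's theorem, $Z-\operatorname{Tr}\gamma_0\lesssim Kw^{3/4}=Kz^{2/3}$. The claim follows since $N\le Z$.

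*Step 4: $\operatorname{Tr}(\gamma_0-P)\lesssim m$.* Let $\sigma$ be the density of $\gamma_0-P$. It is at most $\rho$ and obeys both bounds (b) and (c) of Lemma 3.

Near the nuclei, Hölder's inequality and (2) give
$$
\int_{\delta\le2/z}\rho\lesssim\tau^{3/5}(Kz^{-3})^{2/5}.
$$
The right side equals $Kz^{1/5}$ in Case I and $K^{8/5}N^{1/5}$ in Case II, so it is at most $m$.

Put $r_*=2Z/|\mu|$. Then $U\le-|\mu|/2$ on $\{\delta\ge r_*\}$. Apply (12) with $\chi=\min\{1,(\delta/r_*-1)_+\}$ to the occupied orbitals and sum. This yields
$$
\int_{\delta\ge2r_*}\rho\le\frac{2N}{|\mu|r_*^2}=\frac{N|\mu|}{2Z^2}\lesssim N^{1/3}\le m.
$$

It remains to integrate $\sigma$ over $\{2/z\le\delta\le2r_*\}$. In Case I we use (c) for $\delta\le w^{-1/4}$ and (b) beyond. Note that $2r_*\le4Zw^{-1/4}$. By (1), the integral is at most a constant times
$$
K\int_0^{w^{-1/4}}\big(w+\min\{z,t^{-3}\}\big)\,dt+K\int_{w^{-1/4}}^{4Zw^{-1/4}}\big(t^{-4}+t^{-1}\big)\,dt\lesssim K\big(w^{3/4}+z^{2/3}+\ln4Z\big)\lesssim m.
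$$
In Case II we use (c) with $\kappa^2\le Z/\delta$. By (13) we have $r_*\lesssim K^2N^{2/3}/Z$, so the integral is
$$
\lesssim K\big(wZ^{1/2}r_*^{5/2}+Zr_*\big)\lesssim K^3N^{2/3}=m.
$$
Steps 3 and 4 together bound $N-\operatorname{rank}P$. ∎

We now return to the interacting system. For $\gamma\in\mathcal K$ define the excitation energy
$$
\Xi(\gamma)=\operatorname{Tr}A(\gamma-\gamma_0)=\operatorname{Tr}A_+\gamma+\operatorname{Tr}A_-(1-\gamma)\ge w\operatorname{Tr}P(1-\gamma).\tag{15}
$$
By (11) and Proposition 1, $\mu(N-\operatorname{Tr}\gamma_0)\ge-Cwm$. Hence (10) gives
$$
\mathcal E(\gamma)\ge\mathcal E(\gamma_0)+\Xi(\gamma)-Cwm\qquad\text{if }\operatorname{Tr}\gamma=N.\tag{16}
$$
In the other direction,
$$
E\le\mathcal E(\gamma_0)-\operatorname{Ex}(\gamma_0)\le\mathcal E(\gamma_0)-\operatorname{Ex}(P).\tag{17}
$$
The first inequality is Lieb's variational principle [12, 3], and it holds for non-integer trace as well. Indeed, $\mathcal E-\operatorname{Ex}$ is affine in each eigenvalue of $\gamma_0$ and concave under a transfer between two eigenvalues. So $\gamma_0$ can be rounded, without raising the energy, to a determinant with at most $N$ electrons. Such a determinant has energy at least $E$, because the ground state energy is non-increasing in the electron number. The second inequality follows from $0\le P\le\gamma_0$ and the representation (21) in the appendix.

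**Proposition 2.** Every state $\Psi$, with $\gamma=\gamma_\Psi$, satisfies
$$
\langle H\rangle\ge\mathcal E(\gamma)-\operatorname{Ex}(P)-\tfrac12\Xi(\gamma)-Cwm\ge E+\tfrac12\Xi(\gamma)-C'wm.\tag{18}
$$
In particular, $H\ge E+\frac w2(\mathcal N_P-Cm)$.

*Proof.* Write $\Xi=\Xi(\gamma)$. We have
$$
\langle\mathcal N_P\rangle=N-\operatorname{rank}P+\operatorname{Tr}P(1-\gamma)\le Cm+\Xi/w.
$$
So the number $n$ in Lemma 1 satisfies $n\le Cm+2\Xi/w$, and also $n\le2N$. By (14) and Proposition 1, $T(\gamma)+T(P)\lesssim\Xi+\tau$. The error term in Lemma 1 is therefore at most
$$
CN^{1/6}\big(\Xi^{1/2}+\tau^{1/2}\big)n^{1/3}\le\tfrac14\Xi+CN^{1/3}n^{2/3}+CN^{1/6}\tau^{1/2}n^{1/3}.
$$
Since $n\le2N\le2\tau$, the middle term is bounded by a multiple of the last one. By (8) and Young's inequality,
$$
CN^{1/6}\tau^{1/2}n^{1/3}\le Cwm^{2/3}n^{1/3}\le\tfrac18wn+Cwm\le\tfrac14\Xi+Cwm.
$$
This proves the first inequality in (18). The second follows from (16) and (17). The operator inequality follows from the bound on $\langle\mathcal N_P\rangle$ above. ∎

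*Proof of Theorem 1. Step 1: replacing $P$ by $P'$.* Let $\Phi\in\bigwedge^N\mathcal Y$ be a state of energy at most $\Sigma+1$. By (9), its energy is at most $E+Cwm$. So (18) gives $\Xi(\gamma_\Phi)\lesssim wm$. Using (18) again, together with (17), we find
$$
\mathcal E(\gamma')\le\mathcal E(\gamma_\Phi)+1\le\mathcal E(\gamma_0)+Cwm.
$$
By (15) and (16), $\operatorname{Tr}P(1-\gamma')\lesssim m$. Moreover $\mathcal E(\gamma_0)\le0$ and $wm\le\Theta$, so (4) gives
$$
T(P')\le2T(\gamma')\lesssim\Theta.
$$

Let $\nu_1\ge\nu_2\ge\dots$ be the eigenvalues of $\gamma'$. Then $\sum_{i\le N}\nu_i\ge\operatorname{Tr}P\gamma'\ge N-Cm$, and hence
$$
\sum_{i>N}\nu_i=\sum_{i\le N}(1-\nu_i)\lesssim m.
$$
Put $Q'=1-P'$. The discarded eigenvalues satisfy $\nu_i\le1-\nu_i$, so $\operatorname{Tr}Q'\gamma'\lesssim m$. In the Hilbert–Schmidt norm,
$$
\|Q'P\|_2\le\|Q'\gamma'\|_2+\|(1-\gamma')P\|_2\lesssim m^{1/2}.
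$$
From $Q'\le2(1-P)+2PQ'P$ and the Pauli principle we get $\mathcal N_{P'}\le2\mathcal N_P+Cm$. Write $\mathcal N=\mathcal N_{P'}$ and $\tilde H=H-E\ge0$. Proposition 2 now yields
$$
\tilde H\ge\tfrac w4(\mathcal N-Cm).\tag{19}
$$

*Step 2: the diagonal blocks.* For $u$ in the form domain put $u_j=\mathbf 1(\mathcal N=j)u$. These functions lie in the form domain because the range of $P'$ lies in $H^1$. The sum $\sum_j\langle u_j,\tilde Hu_j\rangle$ is the average over $\theta\in[0,2\pi]$ of $\langle e^{i\theta\mathcal N}u,\tilde He^{i\theta\mathcal N}u\rangle$.

Here $e^{i\theta\mathcal N}=S^{\otimes N}$ with the unitary operator $S=e^{i\theta}+(1-e^{i\theta})P'$, and
$$
S^*(-\Delta)S\le2(-\Delta)+8P'(-\Delta)P'.
$$
By the Pauli principle, $d\Gamma(P'(-\Delta)P')\le T(P')\lesssim\Theta$. Using both bounds on $H$ in (4), we conclude that
$$
\sum_j\langle u_j,\tilde Hu_j\rangle\lesssim\langle u,\tilde Hu\rangle+\Theta\|u\|^2.\tag{20}
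$$

*Step 3: exponential weights.* Let $F=f(\mathcal N)$, where $f(j)=\alpha(j-L_0)_+$ and $\alpha=cm^{-2/3}$. The threshold $L_0$ is chosen below. We have
$$
\operatorname{Re}\langle e^Fu,\tilde He^{-F}u\rangle=\sum_{j,k}\cosh\big(f(j)-f(k)\big)\langle u_j,\tilde Hu_k\rangle.
$$
Since $H$ is a two-body operator, only terms with $|j-k|\le2$ occur. Since $\tilde H\ge0$, the off-diagonal matrix elements are controlled by the diagonal ones through the Cauchy–Schwarz inequality. For small $c$, (20) therefore bounds the sum from below by
$$
\langle u,\tilde Hu\rangle-C\alpha^2\sum_j\langle u_j,\tilde Hu_j\rangle\ge\tfrac12\langle u,\tilde Hu\rangle-C\alpha^2\Theta\|u\|^2.
$$
By (8), $\alpha^2\Theta\le wm$. With (9) and (19) we obtain
$$
\operatorname{Re}\langle e^Fu,(H-\Sigma)e^{-F}u\rangle\ge\tfrac w8\langle u,\mathcal Nu\rangle-C_1wm\|u\|^2,
$$
where $C_1$ does not depend on $L_0$.

Choose $L_0=8(C_1+1)m$ and $G=\mathbf 1(\mathcal N\le L_0)$. Since $\mathcal N\ge L_0(1-G)$, Lemma 2 applies with $\lambda=\Sigma$, $a=wm$ and $b=(C_1+1)wm$. It gives $\|e^F\Psi\|\lesssim\|\Psi\|$ on $\mathcal S_0$, which implies (7). ∎

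## 4 Complexity

### 4.1 Preliminaries

We count arithmetic operations in the real number model. Let $0<\varepsilon\le1/2$ and
$$
\Lambda=\ln(ZR/\varepsilon).
$$
Every fixed polynomial in $N$, $K$, $Z$, $R$ and $1/\varepsilon$ is bounded by $e^{C\Lambda}$.

Our orbitals are Hermite functions, that is, eigenfunctions of $-\Delta+|x|^2$. Put $\mathcal O=d\Gamma(-\Delta+|x|^2)$. The following crude regularity bound is all we need. It is proved in the appendix.

**Lemma 4.** Every $\Psi\in\mathcal S_\varepsilon$ lies in the domain of $\mathcal O$ and satisfies $\|\mathcal O\Psi\|\le e^{C\Lambda}\|\Psi\|$.

### 4.2 Upper bounds

**Theorem 2.** Let $m$ be given by (6). There is a deterministic algorithm which, given $N$, the nuclei, $z$ and $\varepsilon$, uses at most
$$
\exp\big(C(m\Lambda+m^{2/3}\Lambda^2)\big)
$$
operations and returns the following.

(a) Orthonormal Slater determinants $\Phi_1,\dots,\Phi_n$ such that
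$$
\Big\|\Psi-\sum_{v=1}^n\langle\Phi_v,\Psi\rangle\Phi_v\Big\|_{H^1}\le\varepsilon\|\Psi\|_{L^2}\qquad\text{for all }\Psi\in\mathcal S_\varepsilon.
$$

(b) A sequence $(\tilde E_j)$, constant for $j>n$, with $|\tilde E_j-E_j|\le\varepsilon$ for all $j$.

*Proof. Step 1: the orbital space.* Put $\eta=c\varepsilon\Theta^{-2}$. By (4), a normalized $\Psi\in\mathcal S_\varepsilon$ has $\|\Psi\|_{H^1}^2\lesssim\Theta$, and $|\langle u,Hv\rangle|\lesssim\Theta\|u\|_{H^1}\|v\|_{H^1}$. So for small $c$, changing $\Psi$ by at most $\eta$ in $H^1$ changes its Rayleigh quotient by at most $\varepsilon$.

Let $\mathcal Y$ be spanned by the Hermite functions, with both spins, of eigenvalue at most $\Omega$. The projection $\Pi$ onto $\bigwedge^N\mathcal Y$ commutes with $\mathcal O$. We have $\mathcal O\ge\Omega$ on its kernel and $\mathcal O\le N\Omega$ on its range. Also $\|u\|_{H^1}^2\le2\langle u,\mathcal Ou\rangle$.

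By Lemma 4 we can choose $\Omega=e^{C\Lambda}$ such that $N\le M:=\dim\mathcal Y\le e^{C'\Lambda}$ and
$$
\|\Psi-\Pi\Psi\|_{H^1}\le\tfrac12\eta\|\Psi\|,\qquad\Psi\in\mathcal S_\varepsilon.
$$

*Step 2: the determinants.* Take a reference projection $P'$ for $\mathcal Y$. Let $\Phi_1,\dots,\Phi_n$ be the determinant basis of
$$
\mathcal V=\mathcal V(\mathcal Y,P',L),\qquad L=\big\lceil C(m+m^{2/3}\Lambda)\big\rceil.
$$
By (5), $\ln n\lesssim L\Lambda$.

If $\mathcal S_\varepsilon=\{0\}$, then (a) is trivial. Otherwise Step 1 shows that the hypothesis of Theorem 1 holds. The projection $\Pi$ commutes with $\mathcal N_{P'}$, and the projection onto $\mathcal V$ is $\Pi\,\mathbf 1(\mathcal N_{P'}\le L)$. If the constant in $L$ is large enough, (7) gives
$$
\|\Pi\,\mathbf 1(\mathcal N_{P'}>L)\Psi\|_{H^1}\le(2N\Omega)^{1/2}\|\mathbf 1(\mathcal N_{P'}>L)\Psi\|\le\tfrac12\eta\|\Psi\|.
$$
This proves (a), even with $\eta$ in place of $\varepsilon$.

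*Step 3: the energies.* Let $\lambda_1\le\dots\le\lambda_n$ be the eigenvalues of the compression of $H$ to $\mathcal V$, and put $\lambda_j=\infty$ for $j>n$. By the min-max principle, $\lambda_j\ge E_j$.

If $E_j\le\Sigma-\varepsilon$, project the span of the first $j$ eigenfunctions onto $\mathcal V$. The projection is injective on this span, and Steps 1 and 2 give $\lambda_j\le E_j+\varepsilon$. Otherwise $\Sigma-\varepsilon<E_j\le\Sigma$. In both cases,
$$
E_j\le\min\{\lambda_j,\Sigma\}\le E_j+\varepsilon.
$$

The threshold $\Sigma$ is the ground state energy for $N-1$ electrons. So we run the procedure for $1,2,\dots,N$ electrons with accuracy $\varepsilon/(2N)$. Each run replaces $\Sigma$ by the ground state value from the previous run. The errors add up to at most $\varepsilon/2$. The smaller accuracy parameter preserves (a) and changes $\Lambda$ only by a constant factor.

*Step 4: the cost.* The one- and two-electron integrals over $\mathcal Y$ have dimension at most six, and their only singularities are Coulombic. Quadrature gives them to any accuracy $e^{-C\Lambda}$ at cost $e^{C'\Lambda}$. An error $\eta'$ in these integrals changes the compression of $H$ by at most $CM^4\eta'$ in norm.

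To find $\gamma'$ we minimize a convex quadratic function of an $M\times M$ matrix, with coefficients bounded by $e^{C\Lambda}$, to accuracy $1/2$. The Frank–Wolfe method [11] does this in $e^{C\Lambda}$ steps, each of which is an approximate Hermitian eigenproblem of size $M$. We diagonalize the result approximately and drop the small off-diagonal entries. This gives $\gamma'$ in diagonal form, and hence $P'$.

Finally, the Slater–Condon rules give the matrix of $H$ on $\mathcal V$. Its eigenvalues are computed to accuracy $\varepsilon/(2N)$ at a cost polynomial in $n$ and $e^\Lambda$. The total cost is $e^{CL\Lambda}$. ∎

### 4.3 Lower bounds and tractability

Fewer than $\dim\mathcal S_\varepsilon$ linear functionals, even if chosen adaptively, vanish on some normalized $\Psi\in\mathcal S_\varepsilon$. They cannot distinguish $\Psi$ from $-\Psi$, so the worst case error is at least $1$. Lower bounds therefore follow from counting bound states. Part (a) below uses highly charged ions, a regime studied in [6].

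**Theorem 3.**

(a) Let $K=1$, $N=(2\nu^3+\nu)/3$ and $Z=N^3$, with $\nu\in\mathbb N$ large. Then $\dim\mathcal S_1\ge2^{N^{2/3}}$.

(b) For large $N$ there is a neutral system with $K=N$ unit charges and $R\le N^4$ such that $\dim\mathcal S_{1/8}\ge2^N$.

*Proof.* (a) The operator $-\Delta-Z/|x|$ has the eigenvalues $-Z^2/(4j^2)$, with multiplicity $2j^2$. We have $N=\sum_{j<\nu}2j^2+\nu^2$. So the ground space $\mathcal G$ of $H-W$ has dimension
$$
\binom{2\nu^2}{\nu^2}\ge2^{\nu^2}\ge2^{N^{2/3}}.
$$
Let $E^0$ be its energy. Since $W\ge0$, we have $\Sigma\ge E^0+Z^2/(4\nu^2)\ge E^0+cN^{16/3}$.

On $\mathcal G$, (4) gives $\langle\mathbf T\rangle\lesssim\Theta$. Then (3) gives $\langle W\rangle\lesssim ZN^{4/3}=N^{13/3}$. Thus $\langle H\rangle\le\Sigma-1$ on $\mathcal G$, and the min-max principle applies.

(b) Place the nuclei on a line with spacing $N^3$. Localizing to the balls of radius $N^3/2$ around them gives $-\Delta-V\ge-\frac14-CN^{-2}$. Hence $\Sigma\ge-\frac{N-1}4-\frac CN$.

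Now cut off the hydrogen ground states to the balls of radius $N^3/4$. Put one electron of arbitrary spin into each. These $2^N$ determinants span a space on which $\langle H\rangle\le-\frac N4+\frac CN\le\Sigma-\frac18$. ∎

Fix $K\ge1$ and $\beta\ge3$. Consider all systems of Section 1 with at most $K$ nuclei, at most $N$ electrons, and $Z,R\le N^\beta$. Let $n(\varepsilon,N)$ be the number of linear functionals needed, for the worst such system, to approximate every normalized $\Psi\in\mathcal S_\varepsilon$ within $\varepsilon$ in $H^1$. Let $\operatorname{comp}(\varepsilon,N)\ge n(\varepsilon,N)$ be the minimal worst case cost of producing the output of Theorem 2, where each determinant costs at least one operation.

For $s,t>0$, a problem is *$(s,t)$-weakly tractable* [19] if the logarithm of its complexity is $o(\varepsilon^{-s}+N^t)$ as $\varepsilon^{-1}+N\to\infty$.

**Theorem 4.** For all large $N$ and all $0<\varepsilon\le1/2$,
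$$
cN^{2/3}\le\ln n(\varepsilon,N)\le\ln\operatorname{comp}(\varepsilon,N)\le C_{K,\beta}\Big(N^{2/3}\ln\frac N\varepsilon+N^{4/9}\ln^2\frac N\varepsilon\Big).
$$
For either measure of complexity, the problem is $(s,t)$-weakly tractable if and only if $t>2/3$. In particular, there is no curse of dimensionality.

*Proof.* The upper bound is Theorem 2 with $m\le K^3N^{2/3}$, and it holds for all $N$. For the lower bound, apply Theorem 3(a) with the largest $\nu$ such that $(2\nu^3+\nu)/3\le N$.

For $t>2/3$, Young's inequality shows that the upper bound is $o(\varepsilon^{-s}+N^t)$. For $t\le2/3$, the lower bound at fixed $\varepsilon$ excludes tractability. ∎

## 5 Application: neutral atoms and molecules

For a neutral atom we have $m=N^{2/3}$. Configuration interaction at level $O(N^{2/3})$ therefore gives all energy levels to any inverse polynomial *absolute* accuracy, at cost $\exp(O(N^{2/3}\ln N))$. Even the accuracy $\varepsilon=\exp(-N^{2/9})$ costs only $\exp(O(N^{8/9}))$.

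For a neutral molecule of arbitrary geometry, the choice $z=Z$ gives $m\lesssim KN^{2/3}$. If $R$ and $1/\varepsilon$ are polynomially bounded, the cost is $e^{o(N)}$ whenever $K=o(N^{1/3}/\ln N)$.

For a neutral molecule with $K$ nuclei of equal charge $z$ at mutual distances at least $2z^{-1/3}$, we have $N=Kz$ and $m\le K(z^{2/3}+\ln K)$. Up to logarithms, each atom contributes $z^{2/3}$ rather than $z$ to the exponent of the cost.

The lower bound in Theorem 4 concerns the whole family of bound states and comes from highly charged ions. It does not exclude a faster algorithm for the single number $E$ of a neutral atom. We also have not tried to optimize the constants or the dependence on $\varepsilon$. For fixed $N$ and $\varepsilon\to0$, the sparse expansions of [23, 9] have a better rate.

## Appendix

### Proof of Lemma 1 in Section 2

Let $X$ be the indicator function of the ball $B(y,r)$, and put $d\mathsf m=(2\pi)^{-1}r^{-5}\,dr\,dy$. The Fefferman–de la Llave formula [5] reads $|x-x'|^{-1}=2\int X(x)X(x')\,d\mathsf m$. With $N_X=d\Gamma(X)$ it gives
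$$
\langle W\rangle=\int\langle N_X^2-N_X\rangle\,d\mathsf m,\qquad D(\rho_\gamma)=\int(\operatorname{Tr}X\gamma)^2\,d\mathsf m,\qquad\operatorname{Ex}(\gamma)=\int\|X\gamma X\|_2^2\,d\mathsf m.\tag{21}
$$
Put $Q=1-P$ and
$$
a=\operatorname{Tr}X\gamma,\qquad p=\operatorname{Tr}XP,\qquad q=\|XPX\|_2^2,\qquad s=\operatorname{Tr}X\big(Q\gamma Q+P(1-\gamma)P\big).
$$
Then
$$
\langle W\rangle-D(\rho_\gamma)+\operatorname{Ex}(P)=\int I\,d\mathsf m,\qquad I=\langle(N_X-a)^2\rangle-a+q.
$$
Clearly $I\ge-a$. Since $N_X^2\ge N_X$, we also have $I\ge-a^2$. Hence $I\ge-a^{5/3}$.

*Step 1.* We show that
$$
I\ge-s-10(a+p)s^{2/5}.\tag{22}
$$
For $s\ge1$ this follows from $I\ge-a$, so let $s\le1$. Put $b=d\Gamma(PXQ)$ and $J=b^*-b=d\Gamma([X,P])$. Expanding $\|(N_X-a-J)\Psi\|^2\ge0$ gives
$$
\langle(N_X-a)^2\rangle\ge\langle[N_X,J]\rangle-\|J\Psi\|^2.
$$
Here $[N_X,J]=d\Gamma(XP+PX-2XPX)$. Since $XP+PX-X=PXP-QXQ$, we obtain
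$$
\langle[N_X,J]\rangle-a=p-s-2q-2\operatorname{Tr}(\gamma-P)XPX.
$$
From $\gamma^2\le\gamma$ we get $(\gamma-P)^2\le Q\gamma Q+P(1-\gamma)P$. Therefore
$$
|\operatorname{Tr}(\gamma-P)XPX|\le\|X(\gamma-P)\|_2\|XPX\|_2\le s^{1/2}p.
$$

Let $(f_k)$ be an orthonormal basis of the range of $X$. In terms of creation and annihilation operators, $b=\sum_k\mathsf c^*(Pf_k)\,\mathsf c(Qf_k)$. For fermions $\|\mathsf c^*(f)\|=\|f\|$. So the Cauchy–Schwarz inequality gives $\|b\Psi\|^2\le ps$. Moreover,
$$
[b,b^*]=d\Gamma(PXQXP-QXPXQ)\le\operatorname{Tr}PXQXP=p-q.
$$
Hence $\|J\Psi\|\le(p-q)^{1/2}+2(ps)^{1/2}$, and $\|J\Psi\|^2\le p-q+4ps^{1/2}+4ps$. Altogether $I\ge-s-6ps^{1/2}-4ps$, which implies (22).

*Step 2.* Put $T=T(\gamma)+T(P)$. For fixed $r$, Young's convolution inequality and (2) give
$$
\int(a+p)^{5/3}\,dy\lesssim r^5T,\qquad\int s\,dy\lesssim r^3n,\qquad\int a\,dy\lesssim r^3N.
$$
By Hölder's inequality, $\int(a+p)s^{2/5}\,dy\lesssim r^{21/5}T^{3/5}n^{2/5}$.

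We use $I\ge-a^{5/3}$ for $r\le r_1$, the bound $I\ge-a$ for $r\ge r_2$, and (22) for any remaining $r$. This yields
$$
-\int I\,d\mathsf m\lesssim r_1T+\frac n{r_1}+r_2^{1/5}T^{3/5}n^{2/5}+\frac N{r_2}.
$$
Choose $r_1=(n/T)^{1/2}$ and $r_2=N^{5/6}T^{-1/2}n^{-1/3}$, passing to the limit if $n=0$. Since $n\le2N$, every term is $\lesssim N^{1/6}T^{1/2}n^{1/3}$. ∎

### Proof of Lemma 3 in Section 3.2

The operator $\gamma_0$ has finite rank and its orbitals lie in $H^2$. So $\rho$ is bounded and Hölder continuous. Away from the nuclei, $U$ and the eigenfunctions of $A$ are therefore $C^2$, and $\Delta U=4\pi\rho\ge0$.

*Step 1: $U\le C(\delta^{-4}+\delta^{-2})$.* Fix $x_0$ with $U(x_0)>0$. Put $r=\delta(x_0)/2$ and $\omega(t)=(t^{-4}+t^{-2})^{-1}$, with $\omega(0)=0$. Let $y$ maximize $\omega(r-|x-x_0|)U(x)$ over $|x-x_0|\le r$. Put $v=U(y)>0$ and $2s=r-|y-x_0|>0$.

Since $\omega(2s)\le16\,\omega(s)$, we have $U\le16v$ on $B(y,s)$. Also $\omega(r)U(x_0)\le\omega(2s)v$. So it suffices to show that $vs^2\lesssim1$ or $vs^4\lesssim1$.

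Assume that $vs^2$ exceeds a large constant. Let $0\le\chi\le1$ be radial about $y$, supported in $B(y,s/2)$ and equal to $1$ on $B(y,s/4)$, with $|\nabla\chi|\lesssim1/s$. The operator
$$
\gamma_\chi=\chi\,\mathbf 1(-\Delta\le v/2)\,\chi
$$
satisfies $0\le\gamma_\chi\le\chi^2$ and has density $c_0v^{3/2}\chi^2$ with a universal $c_0$. Subharmonicity gives $\int U\chi^2\ge v\int\chi^2$. Hence
$$
\operatorname{Tr}A\gamma_\chi\le c_0v^{3/2}\int\Big(|\nabla\chi|^2-\frac v2\chi^2\Big)\le-cv^{5/2}s^3.
$$

Let $(u_j,e_j)$ be the eigenpairs of $A$ with $e_j<0$. They are fully occupied in $\gamma_0$. By (12),
$$
\operatorname{Tr}A\gamma_\chi\ge-\operatorname{Tr}A_-\chi^2=\sum_je_j\int\chi^2|u_j|^2\ge-Cv\int_{B(y,s/2)}\rho.
$$
So $B(y,s/2)$ carries charge at least $cv^{3/2}s^3$. By Newton's theorem, the mean of $U$ over $\partial B(y,s)$ equals
$$
v+\int_{B(y,s)}\Big(\frac1{|x-y|}-\frac1s\Big)\rho(x)\,dx\ge cv^{3/2}s^2.
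$$
This mean is at most $16v$. Thus $vs^4\lesssim1$.

*Step 2: $U\le Cz/\delta$.* For $z=Z$ this follows from $U\le V$. Otherwise the balls $B(a_l,z^{-1/3})$ are disjoint. In each of them $U-Z_l/|x-a_l|$ is subharmonic, and by Step 1 it is at most $Cz^{4/3}$ on the boundary. The maximum principle gives the claim inside the balls. Outside, it follows from Step 1 because $\delta^{-4}+\delta^{-2}\le2z/\delta$ there. This proves (a).

For the remaining steps, note that the density at $x$ of a finite rank projection is at most $2\sup|u(x)|^2$, with the supremum over unit vectors $u$ in its range. We write $\kappa=\kappa(x)$ and $\delta=\delta(x)$. Both functions vary only by bounded factors on $B(x,\delta/2)$. Moreover, $\kappa\delta\ge1$ if $\delta\ge1/z$.

*Step 3: proof of (b).* Let $u$ be a unit vector in the range of $\mathbf 1(A\le0)$. For $t\le0$ put $u_t=e^{-tA}u$, so that $\|u_t\|\le1$. Let $r=1/(2\kappa)\le\delta/2$. On $B(x,r)$, part (a) gives
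$$
(\partial_t-\Delta)|u_t|^2\le2U|u_t|^2\le C\kappa^2|u_t|^2.
$$
So $e^{-C\kappa^2t}|u_t|^2$ is a nonnegative subsolution of the heat equation. The mean value inequality on $B(x,r)\times(-r^2,0]$ gives $|u(x)|^2\lesssim r^{-5}\cdot r^2\lesssim\kappa^3$.

*Step 4: a gradient bound.* If $\kappa^2\le2w$, then (c) follows from (b). So let $\kappa^2>2w\ge2$. Then $\delta<1$ and $\kappa\lesssim\delta^{-2}$. Put $r=\delta/4$. By (b), $\rho\lesssim\kappa^2/r^2$ on $B(x,2r)$.

The potential $\psi=(\rho\mathbf 1_{B(x,2r)})*|\cdot|^{-1}$ thus satisfies $0\le\psi\lesssim\kappa^2$ and $|\nabla\psi|\lesssim\kappa^2/r$. For large $C$, the function $C\kappa^2-U-\psi$ is harmonic and nonnegative in $B(x,2r)$. On $B(x,r)$ its gradient is therefore at most $3/r$ times its value. It follows that
$$
|\nabla U|\lesssim(\kappa^2+U_-)/r\qquad\text{on }B(x,r).\tag{23}
$$

*Step 5: proof of (c).* Let $u$ be a unit vector in the range of $\mathbf 1(-w\le A\le0)$, so that $\|Au\|\le w$. Use (12) with a cutoff that equals $1$ on $B(x,r)$ and is supported in $B(x,2r)$. This gives
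$$
\int_{B(x,r)}\big(|\nabla u|^2+U_-|u|^2\big)\lesssim\kappa^2.
$$
Let $f=\chi u$, where $\chi\in C_c^\infty(B(x,r))$ satisfies $\chi(x)=1$ and $|\nabla^j\chi|\lesssim r^{-j}$ for $j\le2$. With (23) we obtain
$$
\|\nabla f\|\lesssim\kappa,\qquad\|Af\|\lesssim w+\kappa/r,\qquad\int|\nabla U||f|^2\lesssim\kappa^2/r.
$$

We now use the Morawetz multiplier [15]. Put $g(t,\vartheta)=t\,f(x+t\vartheta)$ for $t>0$ and $\vartheta\in S^2$. Then
$$
t\,Af=-\partial_t^2g-t^{-2}\Delta_{S^2}g-Ug.
$$
Multiply by $\partial_t\bar g$, take real parts and integrate by parts. Since $\partial_tg(0,\vartheta)=f(x)$, the result is
$$
\operatorname{Re}\iint t\,Af\cdot\partial_t\bar g\;dt\,d\vartheta=2\pi|f(x)|^2+\iint\Big(t^{-3}|\nabla_{S^2}g|^2+\tfrac12(\partial_tU)|g|^2\Big)dt\,d\vartheta.
$$
Furthermore, $|\partial_tg|^2=t^2|\partial_tf|^2+\partial_t(t|f|^2)$, so $\iint|\partial_tg|^2\le\|\nabla f\|^2$. We conclude that
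$$
2\pi|u(x)|^2\le\|Af\|\,\|\nabla f\|+\tfrac12\int|\nabla U||f|^2\lesssim w\kappa+\kappa^2/\delta.\qquad∎
$$

### Proof of Lemma 4 in Section 4.1

*Step 1: decay.* Put $\ell=R+8Z/\varepsilon$ and $|x|_\infty=\max_i|x_i|$. For $1\le i\le N$ let $g_i=\min\{1,(|x_i|/\ell-1)_+\}$, and let $g_0=1-\max_{i\ge1}g_i$. Then $\sum_{i=0}^Ng_i^2\ge1/2$. The functions $\chi_i=g_i/(\sum_jg_j^2)^{1/2}$ satisfy
$$
\sum_i\chi_i^2=1,\qquad\sum_i|\nabla\chi_i|^2\le2(N+1)\ell^{-2}\le\varepsilon/4.
$$

For $i\ge1$ we have $V(x_i)\le\varepsilon/8$ on the support of $\chi_i$. If $u$ is antisymmetric, then $\chi_iu$ is antisymmetric in the other $N-1$ variables. So its energy is at least $(\Sigma-\varepsilon/8)\|\chi_iu\|^2$. The function $\chi_0$ is symmetric and supported in $\{|x|_\infty\le2\ell\}$. The IMS localization formula now gives
$$
H-(\Sigma-\varepsilon)\ge\varepsilon/2-C\Theta\,\mathbf 1(|x|_\infty\le2\ell).
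$$

Let $F=\frac12\varepsilon^{1/2}(|x|_\infty-2\ell)_+$ and $F_k=\min\{F,k\}$. Then $|\nabla F_k|^2\le\varepsilon/4$ and
$$
\operatorname{Re}\langle e^{F_k}u,He^{-F_k}u\rangle=\langle u,(H-|\nabla F_k|^2)u\rangle.
$$
Apply Lemma 2 with $a=\varepsilon/4$ and let $k\to\infty$. This yields $\|e^F\Psi\|^2\lesssim\Theta\varepsilon^{-1}\|\Psi\|^2$ for $\Psi\in\mathcal S_\varepsilon$. In particular,
$$
\Big\|\sum_i|x_i|^2\,\Psi\Big\|\le e^{C\Lambda}\|\Psi\|.
$$

*Step 2: smoothness.* By (4), $\|H\Psi\|\lesssim\Theta\|\Psi\|$ and $\|\nabla\Psi\|\lesssim\Theta^{1/2}\|\Psi\|$. Hardy's inequality gives $\|(H-\mathbf T)\Psi\|\lesssim(NZ+N^2)\|\nabla\Psi\|$. Hence $\|\mathbf T\Psi\|\le e^{C\Lambda}\|\Psi\|$. Adding the bounds from the two steps proves the lemma. ∎
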